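\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\cont}{\mathrm{c}}
\newcommand{\cC}{\mathcal{C}_\infty}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Molecular states in quantum percolation]{Molecular states in quantum percolation: dependence on the probability distribution and simplicity of the remaining eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pure point part of the density of states measure for bond percolation on $\Z^d$, $d\ge2$. For all $p_c<p<1$, we prove that it is locally H\"older continuous in $p$ in total variation, and that eigenfunctions supported in boxes of side $R$ exhaust it up to a negative power of $R$. We also prove that it accounts for essentially all degeneracies in a large box. The simple eigenvalues are asymptotically distributed according to the continuous part, and almost all of their eigenvectors are nonzero on almost all of the infinite cluster. The proof adapts the two-step method of Hislop and Marx, a finite range reduction followed by a site-by-site variation of the distribution, to dimensions of cyclic subspaces.
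\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

This paper concerns the Lebesgue decomposition of the density of states for quantum percolation, and the way it depends on the underlying probability distribution. The model is the following.
\begin{description}
\item[{[Perc]}] Let $d\ge2$. Each nearest-neighbor edge of $\Z^d$ is open with probability $p$ and closed otherwise, independently of the others. The Hamiltonian is the adjacency operator on $\ell^2(\Z^d)$,
\[
(A\psi)(x)=\sum_{y:\ \{x,y\}\ \mathrm{open}}\psi(y).
\]
\end{description}
We write $p_c$ for the percolation threshold and $\cC$ for the infinite cluster. The \emph{density of states measure} (DOSm) and its decomposition into a pure point and a continuous part are
\begin{equation}
n_p(f):=\E_p\langle\delta_0,f(A)\delta_0\rangle,\qquad n_p=n_p^{\pp}+n_p^{\cont}.
\end{equation}
The DOSm is the almost sure weak limit of the eigenvalue distributions in large boxes. For $0<p<1$ its atoms are dense in the spectrum. They are produced by finitely supported eigenfunctions, called \emph{molecular states}, which live both on the finite clusters and on $\cC$; see \cite{KE,CCFST,Ves}. This leads to two questions for $p>p_c$.
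\begin{itemize}
\item[(Q1)] Does the pure point part, and in particular its total weight, depend continuously on $p$?
\item[(Q2)] Are the molecular states essentially the only source of degenerate eigenvalues, and of eigenvectors that vanish on large parts of $\cC$?
\end{itemize}
We answer both affirmatively for all $d\ge2$ and $p_c<p<1$. To our knowledge, neither was known for any such $d$ and $p$.

The difficulty in (Q1) is that there are infinitely many atoms. Each one has a weight that is continuous in $p$, so the total weight is lower semicontinuous. However, weight could escape into larger and larger molecular states. This does happen for $d=1$, where $n_p$ is purely atomic for $p<1$ and $n_1$ has no atoms.

\subsection{Context and outline of the proof}\label{sec_context}

The closest earlier work is that of Bordenave, Sen and Vir\'ag \cite{BSV}. They proved that $n_p^{\cont}\ne0$ for $d=2$ and $p>p_c$, using planarity, and asked whether the same holds for all $d$. Their method bounds the weight of the atoms from above, but does not determine it. Related results on other graphs are in \cite{KP,BO}, and \cite{Bor} is a recent survey. The analogue of (Q2) for dense random graphs was settled by Tao and Vu \cite{TV} and by O'Rourke and Touri \cite{OT}. Luh and Vu \cite{LV} proved simplicity for sparser graphs whose degrees still tend to infinity. The limiting spectral measure has no atoms in those models.

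We follow the strategy by which Hislop and Marx \cite{HM1,HM2} proved that the DOSm of a random Schr\"odinger operator is H\"older continuous in the single-site distribution (see also \cite{Sha}). It has two steps.
\begin{description}
\item[Step 1 - Finite range reduction] Up to an error that is a negative power of $R$, replace the quantity of interest by one that involves only a box of side $R$. In \cite{HM2}, the Combes--Thomas estimate controls the distant sites.
\item[Step 2 - Lipschitz property] Change the distribution in that box one site at a time, and then optimize in $R$.
\end{description}

Smooth test functions cannot separate $n_p^{\pp}$ from $n_p^{\cont}$, so the Helffer--Sj\"ostrand formula used in \cite{HM2} is not available for Step 1. We work instead with the dimension $k(X)$ of the cyclic subspace generated by a set $X$ of vertices. It counts the eigenvectors that can be seen from $X$. The molecular states in a box are those that cannot be seen from its boundary. We must therefore show that cutting a large box into smaller ones makes few additional states visible.

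To do so we use small combs that hang from the graph by a single edge. Such combs occur naturally, with a small density. By varying the configuration one block at a time, we show that the cuts see hardly more than the roots of the combs. We then show that the roots see hardly more than the boundary, or than any one vertex of $\cC$. Indeed, an eigenvalue seen only from certain roots is a zero of a minor of the Green function. The minor does not depend on the teeth of those combs, so the random teeth are unlikely to place an eigenvalue at one of its zeros. The Combes--Thomas estimate shows that the minor does not vanish identically.

Several ingredients are known. Bounding multiplicities by the degree of a minor is the idea behind the path matching technique of \cite{BSV}. The submodularity of $k$ is familiar in control theory \cite{Ols}. The use of the teeth is a finite-dimensional form of the Aronszajn--Donoghue argument for rank one perturbations \cite{Sim}.

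\subsection{Boxes and molecular states}

We write $|x|$ for the $\ell^1$-norm and $B_r(x)$ for the corresponding ball. The total variation norm of a measure is $\|\cdot\|$. Let $\Lambda_L:=\{1,\dots,L\}^d$. The \emph{depth} of a vertex in a box $\Lambda$ is its distance to $\Z^d\setminus\Lambda$, and $\partial\Lambda$ is the set of vertices of depth one. The adjacency matrix of the open edges within $\Lambda$ is $A_\Lambda$, and $\dist$ is the graph distance along these edges.

Let $M_E(\Lambda)$ be the space of solutions of $A\psi=E\psi$ supported in $\Lambda\setminus\partial\Lambda$. These are exactly the solutions of $A_\Lambda\psi=E\psi$ that vanish on $\partial\Lambda$, extended by zero. The finite range version of $n_p^{\pp}$ is
\begin{equation}
m_{p,R}:=R^{-d}\sum_E\E_p\big[\dim M_E(\Lambda_R)\big]\,\delta_E .
\end{equation}

\subsection{Statements of the main results}

Fix $p_c<p_0\le p_1<1$ and set
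\begin{equation}\label{eq_beta}
\beta:=\min\{p_0,1-p_1\}\le\tfrac12,\qquad a:=\frac{\log(1-\beta)}{48\,d\,\log\beta}\in\Big(0,\frac1{48d}\Big].
\end{equation}

\begin{theorem}\label{thm_main1}
Assume {\bf[Perc]}. There is a constant $C$, depending only on $d,p_0,p_1$, such that the following hold for all $p,p'\in[p_0,p_1]$.
\begin{itemize}
\item[(i)] For every $R\ge1$, one has $m_{p,R}\le n_p^{\pp}$ and $\|n_p^{\pp}-m_{p,R}\|\le CR^{-a}$.
\item[(ii)] The pure point part is H\"older continuous in total variation:
\[
\|n_p^{\pp}-n_{p'}^{\pp}\|\le C|p-p'|^{\frac a{a+d}}.
\]
\item[(iii)] For every $E\in\R$,
\[
\big|n_p^{\cont}((-\infty,E])-n_{p'}^{\cont}((-\infty,E])\big|\le C|p-p'|^{\frac a{a+d}}.
\]
\end{itemize}
\end{theorem}

For (Q2), let $\mu_L^{\rm s}$ and $\mu_L^{\rm m}$ be the counting measures, divided by $L^d$, of the simple and of the multiple eigenvalues of $A_{\Lambda_L}$. The latter are counted with multiplicity. Let $\nu_L$ be the number of distinct eigenvalues. For a simple eigenvalue $E$, let $\psi_E$ be an eigenvector.

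\begin{theorem}\label{thm_main2}
Assume {\bf[Perc]} with $p_c<p<1$. The following limits hold in probability as $L\to\infty$.
\begin{itemize}
\item[(i)] $\mu_L^{\rm m}\to n_p^{\pp}$ in total variation, $\mu_L^{\rm s}\to n_p^{\cont}$ weakly, and $\nu_L/L^d\to n_p^{\cont}(\R)$.
\item[(ii)] The eigenvectors of the simple eigenvalues have almost full support in $\cC$:
\[
\frac1{L^{2d}}\sum_{E\ \mathrm{simple}}\#\{y\in\cC\cap\Lambda_L:\ \psi_E(y)=0\}\to0 .
\]
\end{itemize}
Moreover $n_p^{\cont}(\R)>0$, so these statements concern a positive proportion of the eigenvalues.
\end{theorem}

\begin{remark}
(i) The atoms of $m_{p,R}$ are algebraic integers of degree at most $R^d$. Hence the atoms of $n_p$ of degree greater than $D$ have total weight at most $CD^{-a/d}$.

(ii) Theorem \ref{thm_main2}(ii) is a unique continuation property for typical eigenvectors. It says nothing about their size, so it is compatible with exponential localization.

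(iii) The positivity of $n_p^{\cont}(\R)$ is a by-product of Step 1. It gives the case $d\ge3$ of the question from \cite{BSV} recalled above.

(iv) We do not treat the endpoints $p_c$ and $1$, and $a$ is surely not optimal. We do not determine the support of $n_p^{\cont}$, or whether it is absolutely continuous.
\end{remark}

From now on $p\in[p_0,p_1]$, and we mostly omit the index $p$. Constants $C$ and $c>0$, and the meaning of ``sufficiently large'', depend only on $d,p_0,p_1$. All vectors are real.

\section{Step 1 - Finite range reduction}\label{sec_step1}

\subsection{Cyclic subspaces}

Let $B$ be a real symmetric matrix indexed by a finite set $V$, and let $X\subseteq V$. We denote by $\mathcal K_B(X)$ the smallest $B$-invariant subspace that contains $\delta_x$ for all $x\in X$, and by $k_B(X)$ its dimension. Let $\mathcal N_E^B(X)$ be the space of solutions of $B\psi=E\psi$ that vanish on $X$. We drop $B$ from the notation when $B=A_\Lambda$.

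\begin{lemma}\label{lem_cyclic}
\begin{itemize}
\item[(i)] $k_B(X)=|V|-\sum_E\dim\mathcal N_E^B(X)$. In particular, $k_B(\{y\})$ is the number of distinct eigenvalues that have an eigenvector which is nonzero at $y$.
\item[(ii)] The increment $k_B(X\cup Z)-k_B(X)$ is nonnegative and nonincreasing in $X$. Consequently,
\begin{equation}\label{eq_subadd}
k_B\Big(X\cup\bigcup_iZ_i\Big)-k_B(X)\le\sum_i\big(k_B(X\cup Z_i)-k_B(X)\big),
\end{equation}
and, for disjoint subsets $Z_i$ of $X$,
\begin{equation}\label{eq_marginal}
\sum_i\big(k_B(X)-k_B(X\setminus Z_i)\big)\le k_B(X).
\end{equation}
\item[(iii)] If two symmetric matrices $B,B'$ differ only in entries indexed by $X\times X$, then $\mathcal K_B(X)=\mathcal K_{B'}(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $\mathcal K_B(X)^\perp$ is the largest invariant subspace whose elements vanish on $X$. This gives (i). The increment in (ii) equals $\dim\mathcal K_B(Z)-\dim(\mathcal K_B(Z)\cap\mathcal K_B(X))$, which is nonincreasing in $X$. Adding or removing the $Z_i$ one at a time gives \eqref{eq_subadd} and \eqref{eq_marginal}. In (iii), the range of $B-B'$ lies in both spaces, so each space is invariant under both matrices.
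\end{proof}

Define $\kappa_R:=R^{-d}\,\E\,k_{A_{\Lambda_R}}(\partial\Lambda_R)$. The next lemma is the qualitative form of the finite range reduction; compare \cite{Ves}.

\begin{lemma}\label{lem_qual}
Let $P_E$ be the projection onto $\ker(A-E)$, and let $\chi$ be the indicator function of $\Lambda_R$. Then
\begin{equation}\label{eq_trace}
\dim M_E(\Lambda_R)\le\Tr(\chi P_E\chi)\le\dim M_E(\Lambda_R)+4dR^{d-1}.
\end{equation}
Moreover, $m_{p,R}\le n_p^{\pp}$ and
\begin{equation}\label{eq_qual}
\|n_p^{\pp}-m_{p,R}\|=\kappa_R-n_p^{\cont}(\R)\to0\quad\text{as }R\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\chi P_E\chi$ is positive and acts as the identity on $M_E(\Lambda_R)$. This gives the first inequality. Its trace is at most its rank, hence at most the dimension of the space of restrictions to $\Lambda_R$ of elements of $\ker(A-E)$. A restriction that vanishes at the vertices of depth one and two belongs to $M_E(\Lambda_R)$. There are at most $4dR^{d-1}$ such vertices, which gives the second inequality.

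Taking expectations yields $0\le n_p(\{E\})-m_{p,R}(\{E\})\le4d/R$. By Lemma \ref{lem_cyclic}(i), $m_{p,R}(\R)=1-\kappa_R$. This proves the identity in \eqref{eq_qual}, and the limit follows by dominated convergence over the atoms.
\end{proof}

\subsection{The two-scale estimate}

Let $\Lambda=\Lambda_L$ and $R:=\lfloor\sqrt L\rfloor$. Tile $\Z^d$ by translates of $\Lambda_R$, with a uniformly random offset that is independent of everything else. Let $\Gamma$ be the set of vertices of depth greater than $R$ in $\Lambda$ that lie on the boundary of their tile. Then
\begin{equation}\label{eq_gridprob}
\Prob(x\in\Gamma)\le2d/R\quad\text{for all }x .
\end{equation}
We write $y\leftrightarrow\partial\Lambda$ if $y$ is joined to $\partial\Lambda$ by an open path in $\Lambda$. The main result of this section is the following.

\begin{prop}\label{prop_twoscale}
For all sufficiently large $L$:
\begin{itemize}
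\item[(i)] $\E\big[k(\Gamma\cup\partial\Lambda)-k(\partial\Lambda)\big]\le R^{-a}\,\E\,k(\partial\Lambda)+R^{-1/4}L^d$.
\item[(ii)] For every vertex $y$ of depth greater than $R$,
\[
\E\big[\one_{y\leftrightarrow\partial\Lambda}\,\big(k(\Gamma\cup\{y\})-k(\{y\})\big)\big]\le R^{-a}L^d .
\]
\item[(iii)] $\E\,k(\partial\Lambda)\ge R^{-1/3}L^d$.
\end{itemize}
\end{prop}

We first set up the objects used in the proof. Let $\ell$ be the largest integer with $\beta^{8d\ell}\ge R^{-1/3}$, and put $q:=\beta^{8d\ell}$. By \eqref{eq_beta},
\begin{equation}\label{eq_param}
R^{-1/3}\le q\le CR^{-1/3},\qquad\ell\le C\log R,\qquad(1-\beta)^\ell\le CR^{-2a},\qquad4^\ell\le q^{-\frac1{4d}} .
\end{equation}

\smallskip\noindent{\bf Ladders.}
Let $Q:=\{1,\dots,2\ell\}\times\{1,2\}\times\{1\}^{d-2}$. The \emph{ports} of $Q$ are the vertices outside $Q$ that are adjacent to it, and $\overline Q$ is $Q$ together with its ports. The \emph{edges of $Q$} are those with at least one endpoint in $Q$. There are at most $8d\ell$ ports and at most $8d\ell$ edges.

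For $u\in\{0,\dots,2\ell+1\}^d$, let $\Xi_u$ be the set of $\xi\in u+(2\ell+2)\Z^d$ such that all vertices of $\overline Q+\xi$ have depth greater than $R/2$ in $\Lambda$. We call the sets $Q+\xi$, $\xi\in\Xi_u$, \emph{ladders}. For fixed $u$, the sets $\overline Q+\xi$ are disjoint. Put $x_\xi:=\xi+(1,\dots,1)\in Q+\xi$. Every vertex of depth greater than $R$ equals $x_\xi$ for some $u$ and some $\xi\in\Xi_u$. We keep $u$ fixed until Section \ref{sec_proofprop}.

\smallskip\noindent{\bf Combs.}
A port $v$ has exactly one neighbor $v_1$ in the ladder. Let $v_1,\dots,v_\ell$ be consecutive vertices in the row of $v_1$, heading towards the farther end of that row. The $\ell$ edges that join these vertices to the other row are the \emph{teeth}. We say that the ladder is a \emph{comb at $v$} if the path $v,v_1,\dots,v_\ell$ is open and all other edges of the ladder, except possibly the teeth, are closed. The ladder is \emph{empty} if all its edges are closed. These events are disjoint, each has probability at least $q$, and being a comb at $v$ is independent of the teeth.

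Let $b\in\{0,1\}^\ell$ be the state of the teeth and $T_b$ the adjacency matrix of the open edges within the ladder. Define
\[
\sigma_b(z):=\langle\delta_{v_1},(z-T_b)^{-1}\delta_{v_1}\rangle .
\]
This function does not depend on the port. It equals $s_1$, where $s_{\ell+1}=0$ and
\[
z-\frac1{s_j(z)}=\frac{b_j}z+s_{j+1}(z),\qquad1\le j\le\ell .
\]
Since $zs_j(z)\to1$ as $z\to\infty$ for $j\le\ell$, the function $s_j$ determines $b_j$, and then $s_{j+1}$. Thus the $2^\ell$ rational functions $\sigma_b$ are distinct. Each has degree at most $2\ell$.

Let $\mathcal E$ be the set of real $E$ such that $E$ is an eigenvalue of some $T_b$, or $\sigma_b(E)=\sigma_{b'}(E)$ for some $b\ne b'$. Then
\begin{equation}\label{eq_exceptional}
|\mathcal E|\le C\ell\,4^\ell\le C\ell\,q^{-\frac1{4d}} .
\end{equation}

\smallskip\noindent{\bf Marks.}
Using independent coins, we give some empty ladders the mark $0$ and some combs at $v$ the mark $v$. We choose the coins so that, for each ladder and each of its ports $v$,
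\[
\Prob(\text{mark }0)=q^2,\qquad\Prob(\text{mark }v)=q .
\]
The marks do not change the law of the edges. Conditionally on the marks and on all other edges, the teeth of the marked combs are independent Bernoulli variables with parameter $p$. If a ladder has the mark $v$, we call $v$ its \emph{root}.

Let $O$ be the union of all marked ladders and all roots. Let $O^+$ be $O$ together with the ports of the ladders with mark $0$.

\subsection{Varying one ladder at a time}

The \emph{state} $s_\xi$ of a ladder consists of its edge configuration and its mark, if it has one. After translation to $Q$, the states are independent and identically distributed.

\begin{lemma}\label{lem_vary}
Assign a set $X(s)\subseteq\overline Q$ to each state $s$, and let $X:=\bigcup_\xi(X(s_\xi)+\xi)$. Let $Z\subseteq\overline Q$, and let $\mathcal S,\mathcal S'$ be sets of states with $\Prob(\mathcal S')>0$. Suppose that for all $s\in\mathcal S$ and $s'\in\mathcal S'$,
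\begin{itemize}
\item[(a)] $X(s)\cup Z\subseteq X(s')$, and
\item[(b)] the configurations of $s$ and $s'$ differ only on edges with both endpoints in $X(s')$.
\end{itemize}
Then
\[
\sum_{\xi\in\Xi_u}\E\Big[\one_{s_\xi\in\mathcal S}\,\big(k(X\cup(Z+\xi))-k(X)\big)\Big]\le\frac{\Prob(\mathcal S)}{\Prob(\mathcal S')}\,\E\,k(X).
\]
\end{lemma}

\begin{proof}
1. By summing over $s$, we may assume that $\mathcal S=\{s\}$. Let $f_\xi(t)$ be the value that $k(X)$ takes when the state at $\xi$ is replaced by $t$. Both the graph and the set $X$ change under this replacement. The function $f_\xi$ is independent of $s_\xi$.

If $s_\xi=s$, then (a), (b) and Lemma \ref{lem_cyclic}(iii) show that $k(X\cup(Z+\xi))\le f_\xi(s')$ for every $s'\in\mathcal S'$. Averaging over $s'$, we bound the term with index $\xi$ by
\[
\frac{\Prob(\mathcal S)}{\Prob(\mathcal S')}\,\E\Big[\one_{s_\xi\in\mathcal S'}\,\big(f_\xi(s_\xi)-f_\xi(s)\big)\Big].
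\]

\noindent
2. Fix a realization, and let $I:=\{\xi:s_\xi\in\mathcal S'\}$. Let $B$ be the adjacency matrix obtained by putting the configuration of $s$ into all ladders with $\xi\in I$. For $\xi\in I$, put $Z_\xi:=(X(s_\xi)\setminus X(s))+\xi$. By (b) and Lemma \ref{lem_cyclic}(iii),
\[
f_\xi(s_\xi)=k(X)=k_B(X),\qquad f_\xi(s)=k_B(X\setminus Z_\xi).
\]
The sets $Z_\xi$ are disjoint. Hence \eqref{eq_marginal} gives $\sum_{\xi\in I}(f_\xi(s_\xi)-f_\xi(s))\le k(X)$.
\end{proof}

We apply the lemma twice. First take $X=O$ and $Z=\{v\}$ for a port $v$, with $\mathcal S$ and $\mathcal S'$ the states that have the marks $0$ and $v$, respectively. Summing over the ports and using \eqref{eq_subadd}, we get
\begin{equation}\label{eq_ports}
\E\big[k(O^+)-k(O)\big]\le8d\ell q\;\E\,k(O).
\end{equation}
Next take $X=O^+$ and $Z=\{(1,\dots,1)\}$, with $\mathcal S$ all states and $\mathcal S'$ the state that has the mark $0$. This gives
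\[
\sum_{\xi\in\Xi_u}\E\big[k(O^+\cup\{x_\xi\})-k(O^+)\big]\le q^{-2}\,\E\,k(O^+).
\]
Let $\Gamma_u:=\Gamma\cap\{x_\xi:\xi\in\Xi_u\}$. Since $\Gamma$ is independent of the edges and marks, \eqref{eq_subadd}, \eqref{eq_gridprob} and \eqref{eq_ports} imply
\begin{equation}\label{eq_dominate}
\E\big[k(O^+\cup\Gamma_u)-k(O)\big]\le\Big(8d\ell q+\frac{4d}{Rq^2}\Big)\E\,k(O)\le C\ell R^{-1/3}\,\E\,k(O).
\end{equation}

\subsection{Removing the combs}

We first remove a well separated set of roots.

\begin{lemma}\label{lem_remove}
Fix the marks and a set $U$ of roots. Fix all edges except the teeth of the combs rooted in $U$, and let $\E_U$ denote the expectation over these teeth. Let $Y\subseteq\Lambda$ be disjoint from $U$ and from the ladders of these combs. Suppose that each $x\in U$ is joined to a vertex $w(x)\in Y$ with
\begin{equation}\label{eq_witness}
\dist(w(x),x)<\dist(w(x),x')\quad\text{for all }x'\in U\setminus\{x\}.
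\end{equation}
Then
\[
\E_U\big[k(Y\cup U)-k(Y)\big]\le(1-\beta)^\ell\,\E_U\,k(Y\cup U)+|\mathcal E|\,|U| .
\]
\end{lemma}

\begin{proof}
1. Let $V$ be $\Lambda$ without the ladders rooted in $U$, and let $B$ be the restriction of $A_\Lambda$ to $V$. Neither $B$ nor the distances between vertices of $V$ depend on the teeth in question.

For large $z$, the Neumann series gives the Combes--Thomas estimate \cite{CT} together with a matching lower bound. Namely, if $w$ and $x$ are joined, then
\[
(z-B)^{-1}(w,x)=\big(g(w,x)+O(1/z)\big)\,z^{-\dist(w,x)-1},
\]
where $g(w,x)\ge1$ is the number of shortest paths between them. Otherwise this entry is zero. Consider the minor
\[
G(z):=\big((z-B)^{-1}(w(x),x')\big)_{x,x'\in U}.
\]
Multiply its row $x$ by $z^{\dist(w(x),x)+1}$. By \eqref{eq_witness}, the result converges to a positive diagonal matrix as $z\to\infty$. So $G(z)$ is invertible for large $z$.

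\noindent
2. For $E\in\R$, let
\[
W_E:=\{\psi\in\R^V:\ \psi|_Y=0,\ (B-E)\psi\text{ is supported in }U\}.
\]
It contains $\mathcal N_E^B(Y\cup U)$. Let $r_E$ be the codimension of this subspace in $W_E$. We claim that
\begin{equation}\label{eq_count}
\sum_Er_E\le k(Y\cup U)\quad\text{for every state of the teeth.}
\end{equation}
To see this, consider the $|V|\times|V|$ matrix
\[
F(z):\ \psi\mapsto\Big(((B-z)\psi)|_{V\setminus U},\ (\psi(w(x)))_{x\in U}\Big).
\]
For large $z$, a vector in its kernel has the form $(z-B)^{-1}f$, where $f$ is supported in $U$ and $G(z)f=0$. By part 1, $f=0$. Thus $\det F$ is a nonzero polynomial of degree at most $|V|$. It vanishes at $E$ to order at least $\dim\ker F(E)\ge\dim W_E$. So $\sum_E\dim W_E\le|V|$, and Lemma \ref{lem_cyclic}(i) gives $\sum_Er_E\le k_B(Y\cup U)$.

Finally, the space $\mathcal K(Y\cup U)+\R^{\Lambda\setminus V}$ is invariant under $B\oplus0$. It therefore contains $\mathcal K_B(Y\cup U)\oplus\R^{\Lambda\setminus V}$. Hence $k_B(Y\cup U)\le k(Y\cup U)$, which proves \eqref{eq_count}.

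\noindent
3. Let $E\notin\mathcal E$, and let $b_x$ be the state of the teeth of the comb rooted at $x$. We can solve the eigenvalue equation on each comb in terms of the value at its root. Thus restriction to $V$ identifies $\ker(A_\Lambda-E)$ with the solutions of
\begin{equation}\label{eq_reduced}
(B-E)\psi=-\sum_{x\in U}\sigma_{b_x}(E)\,\psi(x)\,\delta_x .
\end{equation}
Fix $x\in U$ and the teeth of the other combs. Suppose that $\psi$ and $\psi'$ solve \eqref{eq_reduced} for $b_x=b$ and $b_x=b'$, respectively. The symmetry of $B$ gives
\[
\big(\sigma_b(E)-\sigma_{b'}(E)\big)\,\psi(x)\,\psi'(x)=0 .
\]
So at most one value of $b_x$ admits a solution with $\psi(x)\ne0$. Therefore, with respect to the teeth,
\begin{equation}\label{eq_anti}
\Prob\big(\text{some }\psi\in\ker(A_\Lambda-E)\text{ has }\psi(x)\ne0\big)\le(1-\beta)^\ell .
\end{equation}

\noindent
4. On $W_E$, the functionals $\psi(x)$ and $((B-E)\psi)(x)$, $x\in U$, have the common kernel $\mathcal N_E^B(Y\cup U)$. Some $r_E$ of them already have this common kernel. Let $U_E\subseteq U$ be the set of vertices that they involve. Then $|U_E|\le r_E$, and $U_E$ does not depend on the teeth.

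Let $E\notin\mathcal E$ and $\psi\in\mathcal N_E(Y\cup U_E)$. By \eqref{eq_reduced}, the restriction of $\psi$ to $V$ lies in $W_E$, and both functionals vanish on it at each $x\in U_E$. So $\psi$ vanishes on all of $U$. It follows that $\dim\mathcal N_E(Y)-\dim\mathcal N_E(Y\cup U)$ is at most the number of $x\in U_E$ at which some element of $\ker(A_\Lambda-E)$ is nonzero. By \eqref{eq_anti}, its expectation is at most $(1-\beta)^\ell r_E$.

For $E\in\mathcal E$, the same difference is at most $|U|$. Summing over $E$, and using Lemma \ref{lem_cyclic}(i) and \eqref{eq_count}, completes the proof.
\end{proof}

We now remove all the roots, in a polylogarithmic number of rounds.

\begin{lemma}\label{lem_removeall}
Let $Y=\partial\Lambda$, or let $Y=\{y\}$ with $y$ of depth greater than $R$. Let $\Omega_Y$ be the sure event in the first case, and the event $\{y\leftrightarrow\partial\Lambda\}$ in the second. For sufficiently large $L$,
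\[
\E\big[\one_{\Omega_Y}\big(k(O\cup Y)-k(Y)\big)\big]\le(\log R)^CR^{-2a}\;\E\,k(O\cup Y)+q^{1-\frac1{3d}}L^d .
\]
\end{lemma}

\begin{proof}
1. Put $h:=\lceil(\log R)^3\rceil$ and $\rho:=3(11h)^d$. Let $\mathcal F$ be the $\sigma$-algebra generated by the marks and all edges except the teeth of the marked combs. Let $\Lambda^\circ$ be the graph of open edges in $\Lambda$, with the ladders of the marked combs deleted. It is $\mathcal F$-measurable. Deleting the combs does not change the distances between the remaining vertices.

Let $S$ be the set of roots that are joined to $Y$ in $\Lambda^\circ$. Let $\mathcal A\in\mathcal F$ be the event that
\begin{itemize}
\item[(a)] $Y$ contains no root and no vertex of the ladder of a marked comb;
\item[(b)] every root outside $S$ lies in a component of $\Lambda^\circ$ with at most $(17h)^d$ vertices;
\item[(c)] $\dist(x,x')\le\rho|x-x'|$ for all $x,x'\in S$.
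\end{itemize}
Condition (a) fails with probability at most $8d\ell q$. Suppose that (a), $\Omega_Y$ and the event $\mathcal G$ of Lemma \ref{lem_geometry} all hold. Since the roots and $y$ have depth greater than $8h$, that lemma shows that $S$ consists exactly of the large roots, in the sense of the appendix. Then (b) and (c) hold as well. Therefore
\begin{equation}\label{eq_bad}
\Prob(\Omega_Y\setminus\mathcal A)\le8d\ell q+CL^de^{-\sqrt h}\le C\ell q .
\end{equation}

\noindent
2. Assume that $\mathcal A$ occurs, and let $K$ be the number of marked ladders, so that $\E K\le C\ell qL^d$. Add to $\mathcal K(S\cup Y)$ all vectors supported on the marked ladders and on the components in (b). The result is an invariant subspace that contains $\delta_x$ for all $x\in O\cup Y$. Hence
\begin{equation}\label{eq_small}
k(O\cup Y)\le k(S\cup Y)+\big(4\ell+(17h)^d\big)K .
\end{equation}

\noindent
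3. We partition $S$ in an $\mathcal F$-measurable way. Let $S_0:=S$. Let $S_{i+1}$ be a maximal subset of $S_i$ whose points satisfy $|x-x'|\ge2^{i+1}$ pairwise. After at most $C\log L$ steps, at most one point is left.

Each $x\in S_i\setminus S_{i+1}$ has a point $w(x)\in S_{i+1}$ with $|x-w(x)|<2^{i+1}$. At most $C\rho^d$ points of $S_i$ lie in any ball of radius $(\rho+1)2^{i+1}$. By greedy coloring, we split $S_i\setminus S_{i+1}$ into at most $C\rho^d$ classes, such that $|x-x'|>(\rho+1)2^{i+1}$ for distinct points of the same class. For such points, (c) gives
\[
\dist(w(x),x)<\rho\,2^{i+1}<|w(x)-x'|\le\dist(w(x),x').
\]

List all the classes in order of increasing $i$. If a point $x$ is left at the end, make it the last class, and let $w(x)$ be a vertex of $Y$ joined to $x$. We obtain a partition $S=U_1\cup\dots\cup U_J$ with $J\le(\log R)^C$. For each $j$, Lemma \ref{lem_remove} applies to $U_j$ and $Y\cup U_{j+1}\cup\dots\cup U_J$.

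\noindent
4. Summing these $J$ inequalities, we find that on $\mathcal A$,
\[
\E\big[k(S\cup Y)-k(Y)\,\big|\,\mathcal F\big]\le J(1-\beta)^\ell\,\E\big[k(O\cup Y)\,\big|\,\mathcal F\big]+|\mathcal E|K .
\]
We combine this with \eqref{eq_small}, and use \eqref{eq_bad} and $k\le L^d$ outside $\mathcal A$. By \eqref{eq_param}, $J(1-\beta)^\ell\le(\log R)^CR^{-2a}$. By \eqref{eq_exceptional}, the remaining terms add up to at most $(\log R)^Cq^{1-\frac1{4d}}L^d$. For large $L$, this is at most $q^{1-\frac1{3d}}L^d$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_twoscale}}\label{sec_proofprop}

1. Let $Y$ be as in Lemma \ref{lem_removeall}. By Lemma \ref{lem_cyclic}(ii),
\[
k(\Gamma_u\cup Y)-k(Y)\le\big[k(O\cup Y)-k(Y)\big]+\big[k(O^+\cup\Gamma_u)-k(O)\big].
\]
Hence \eqref{eq_dominate} and Lemma \ref{lem_removeall} give
\begin{equation}\label{eq_oneshift}
\E\big[\one_{\Omega_Y}\big(k(\Gamma_u\cup Y)-k(Y)\big)\big]\le(\log R)^CR^{-2a}\,\E\,k(O\cup Y)+q^{1-\frac1{3d}}L^d .
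\end{equation}
The set $\Gamma$ is the union of the $(2\ell+2)^d\le(\log R)^C$ sets $\Gamma_u$, and $q^{1-\frac1{3d}}\le CR^{-5/18}$. For $Y=\{y\}$, we bound $k(O\cup Y)$ by $L^d$ and sum over $u$, using \eqref{eq_subadd}. This proves (ii).

For $Y=\partial\Lambda$, Lemma \ref{lem_removeall} also implies
\begin{equation}\label{eq_absorb}
\E\,k(O\cup\partial\Lambda)\le2\,\E\,k(\partial\Lambda)+2q^{1-\frac1{3d}}L^d .
\end{equation}
Inserting this into \eqref{eq_oneshift} and summing over $u$ proves (i).

\noindent
2. For (iii), fix $u$ and put $r:=\lceil q^{-\frac1{2d}}\rceil<R/2$. Call a root $v$ \emph{useful} if its cluster is infinite and $B_{2r}(v)$ contains no other root. For a useful root and $0\le j\le r$, the vector $A_\Lambda^j\delta_v$ is supported within graph distance $j$ of $v$, and it is positive at some vertex at distance exactly $j$. So these $r+1$ vectors are linearly independent. Different useful roots give vectors with disjoint supports. Thus $k(O)$ is at least $r$ times the number of useful roots.

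Consider one ladder. With probability at least $\Prob_{p_0}(0\in\cC)>0$, one of its ports is joined to infinity without using its edges. This event is independent of the state of the ladder. So the ladder has a root in an infinite cluster with probability at least $cq$. The probability that it has a root with another root within distance $2r$ is at most $C(r+\ell)^d(\ell q)^2=o(q)$. Since $|\Xi_u|\ge c\ell^{-d}L^d$, we conclude that
\[
\E\,k(O)\ge c\,\ell^{-d}\,q^{1-\frac1{2d}}L^d .
\]
Together with \eqref{eq_absorb}, this gives $\E\,k(\partial\Lambda)\ge qL^d\ge R^{-1/3}L^d$ for large $L$. \qed

\section{Step 2 - Lipschitz property}\label{sec_step2}

The measure $m_{p,R}$ involves only finitely many edges, so we can change their distribution one at a time.

\begin{prop}\label{prop_lipschitz}
For all $p,p'\in[0,1]$, $R\ge1$ and $E\in\R$,
\begin{align}
\|m_{p,R}-m_{p',R}\|&\le2dR^d\,|p-p'|,\label{eq_lip1}\\
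\big|n_p((-\infty,E])-n_{p'}((-\infty,E])\big|&\le d\,|p-p'| .\label{eq_lip2}
\end{align}
\end{prop}

\begin{proof}
1. The measure $m_{p,R}$ is the expectation of a positive measure of mass at most one, which depends on at most $dR^d$ edges. Changing the parameter of one edge from $p$ to $p'$ changes this expectation by at most $2|p-p'|$ in total variation. This proves \eqref{eq_lip1}.

\noindent
2. Opening an edge adds to $A_{\Lambda_L}$ a matrix with one positive and one negative eigenvalue. So it changes the number of eigenvalues in $(-\infty,E]$ by at most one. The expectations of this number at $p$ and at $p'$ therefore differ by at most $dL^d|p-p'|$. Dividing by $L^d$ and letting $L\to\infty$ gives \eqref{eq_lip2} whenever $E$ is an atom of neither measure. The general case follows by right continuity.
\end{proof}

\section{Proof of the main theorems}

Write $\gamma:=n_p^{\cont}(\R)$. By Lemma \ref{lem_qual}, $\kappa_R\ge\gamma$ and $\kappa_R\to\gamma$.

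We first relate $k(\Gamma)$ to $\kappa_R$. Call a tile $T$ \emph{inner} if all its vertices have depth greater than $R+1$ in $\Lambda$. The inner tiles cover all vertices of depth greater than $2R$, hence at least $(1-4d/R)L^d$ vertices. Every edge that leaves an inner tile has both endpoints in $\Gamma$. By Lemma \ref{lem_cyclic}(iii), we may close these edges without changing $k(\Gamma)$. Thus
\[
k(\Gamma)\ge\sum_{T\ \mathrm{inner}}k_{A_T}(\partial T).
\]
Given the offset, the terms are independent, lie in $[0,R^d]$, and have mean $\kappa_RR^d$. The variance of the sum is therefore at most $L^dR^d\le L^{2d}R^{-d}$. It follows that
\begin{equation}\label{eq_tiles}
\E\,k(\Gamma)\ge\Big(1-\frac{4d}R\Big)\kappa_RL^d,\qquad\E\big(\gamma L^d-k(\Gamma)\big)_+\le\frac{CL^d}R .
\end{equation}

Now take $L=R^2$. The first bound in \eqref{eq_tiles} and Proposition \ref{prop_twoscale}(i) give
\[
\Big(1-\frac{4d}R\Big)\kappa_R\le(1+R^{-a})\,\kappa_{R^2}+R^{-1/4}.
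\]
Hence, for all sufficiently large $R$,
\begin{equation}\label{eq_recursion}
\kappa_{R^2}\ge(1-2R^{-a})\,\kappa_R-R^{-1/4}.
\end{equation}

\subsection{Proof of Theorem \ref{thm_main1}}

Since $\kappa_R\le1$, \eqref{eq_recursion} implies $\kappa_R-\kappa_{R^2}\le3R^{-a}$. Summing along the scales $R,R^2,R^4,\dots$ gives $\kappa_R-\gamma\le CR^{-a}$ for large $R$. After increasing $C$, this holds for all $R$. By Lemma \ref{lem_qual}, this proves (i).

Part (i) and \eqref{eq_lip1} show that, for every $R\ge1$,
\[
\|n_p^{\pp}-n_{p'}^{\pp}\|\le2CR^{-a}+2dR^d|p-p'| .
\]
For $p\ne p'$, the choice $R=\lceil|p-p'|^{-\frac1{a+d}}\rceil$ proves (ii). Part (iii) follows from (ii) and \eqref{eq_lip2}. \qed

\subsection{Proof of Theorem \ref{thm_main2}}

We take $p_0=p_1=p$.

\noindent
1. We first show that $\gamma>0$. By Proposition \ref{prop_twoscale}(iii), $\kappa_{R^2}\ge R^{-1/3}$ for large $R$. Apply \eqref{eq_recursion} at the scales $R^2,R^4,\dots$. For large $R$, the product of the factors is at least $1/2$, and the subtracted terms add up to at most $2R^{-1/2}$. So
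\[
\gamma\ge\tfrac12R^{-1/3}-2R^{-1/2}>0 .
\]

\noindent
2. Let $e_L(E)$ be the multiplicity of $E$ as an eigenvalue of $A_{\Lambda_L}$. Since $e_L(E)\ge\dim M_E(\Lambda_L)$, \eqref{eq_trace} and the ergodic theorem show that, almost surely,
\begin{equation}\label{eq_mult}
\liminf_{L\to\infty}L^{-d}e_L(E)\ge n_p(\{E\})\quad\text{for every atom }E .
\end{equation}
Given $\varepsilon>0$, choose a finite set $\mathcal D$ of atoms with $n_p(\mathcal D)\ge1-\gamma-\varepsilon$. Let $t_L$ be the number of eigenvalues outside $\mathcal D$, counted with multiplicity. By \eqref{eq_mult}, $\limsup t_L/L^d\le\gamma+\varepsilon$ almost surely. As $\nu_L\le t_L+|\mathcal D|$ and $\varepsilon$ is arbitrary,
\begin{equation}\label{eq_upper}
\limsup_{L\to\infty}\nu_L/L^d\le\gamma\quad\text{almost surely.}
\end{equation}

\noindent
3. Let $y$ have depth greater than $R=\lfloor\sqrt L\rfloor$. If $y\in\cC$, then $y\leftrightarrow\partial\Lambda$. So Proposition \ref{prop_twoscale}(ii) and the second bound in \eqref{eq_tiles} give
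\[
\E\Big[\one_{y\in\cC}\,\big(\gamma L^d-k(\{y\})\big)_+\Big]\le CR^{-a}L^d .
\]
There are only $o(L^d)$ other vertices, so
\begin{equation}\label{eq_single}
L^{-2d}\;\E\sum_{y\in\cC\cap\Lambda_L}\big(\gamma L^d-k(\{y\})\big)_+\to0 .
\end{equation}
By Lemma \ref{lem_cyclic}(i), $k(\{y\})\le\nu_L$. Also, $L^{-d}|\cC\cap\Lambda_L|$ converges almost surely to a positive constant. Hence \eqref{eq_single} and \eqref{eq_upper} show that $\nu_L/L^d\to\gamma$ in probability.

\noindent
4. The number of simple eigenvalues is at most $\nu_L$. It is at least $2(\nu_L-|\mathcal D|)-t_L$, because each multiple eigenvalue outside $\mathcal D$ contributes at least two to $t_L$. Since $\varepsilon$ is arbitrary, $\mu_L^{\rm s}(\R)\to\gamma$, and so $\mu_L^{\rm m}(\R)\to n_p^{\pp}(\R)$, in probability. Now
\[
\|\mu_L^{\rm m}-n_p^{\pp}\|=\mu_L^{\rm m}(\R)-n_p^{\pp}(\R)+2\sum_E\big(n_p(\{E\})-\mu_L^{\rm m}(\{E\})\big)_+ .
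\]
The sum tends to zero almost surely, by \eqref{eq_mult} and dominated convergence. Thus $\mu_L^{\rm m}\to n_p^{\pp}$ in total variation. Since $\mu_L^{\rm s}+\mu_L^{\rm m}\to n_p$ weakly, we also get $\mu_L^{\rm s}\to n_p^{\cont}$. This proves (i).

\noindent
5. By Lemma \ref{lem_cyclic}(i), the number of simple eigenvalues $E$ with $\psi_E(y)=0$ is at most
\[
\nu_L-k(\{y\})\le(\nu_L-\gamma L^d)_++\big(\gamma L^d-k(\{y\})\big)_+ .
\]
Summing over $y\in\cC\cap\Lambda_L$, and using \eqref{eq_upper} and \eqref{eq_single}, proves (ii). \qed

\section{Appendix: Geometry of supercritical clusters}

We use one quantitative result from percolation theory, the local uniqueness of large clusters. On $\Z^d$ it goes back to \cite{GM,Pis}. For the form stated here, and for its uniformity in $p$, see \cite{CMT} and \cite{Dem}.

Given an integer $h$, call a vertex $x$ \emph{large} if its cluster contains a vertex $x'$ with $|x-x'|\ge8h$. The cluster of any other vertex has at most $(17h)^d$ vertices.

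\begin{theorem}\label{thm_unique}
Let $d\ge2$ and $p_0>p_c$. There is $h_0$ such that, for all $h\ge h_0$, $p\ge p_0$ and $v\in\Z^d$, the following holds with probability at least $1-e^{-\sqrt h}$. The ball $B_h(v)$ contains a large vertex, and any two large vertices of $B_{2h}(v)$ are joined by an open path in $B_{5h}(v)$.
\end{theorem}

\begin{lemma}\label{lem_geometry}
Let $h_0\le h\le L$. Let $\mathcal G$ be the event that the conclusion of Theorem \ref{thm_unique} holds for all $v$ within distance $2h$ of $\Lambda=\Lambda_L$. Then $\Prob(\mathcal G)\ge1-CL^de^{-\sqrt h}$. On $\mathcal G$, the following hold for all vertices $x,x'$ of depth greater than $8h$.
\begin{itemize}
\item[(i)] If $x$ and $x'$ are large, then $\dist(x,x')\le3(11h)^d\,|x-x'|$.
\item[(ii)] The vertex $x$ is large if and only if $x\leftrightarrow\partial\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The probability estimate is a union bound. On $\mathcal G$, choose a large vertex $y_v\in B_h(v)$ for each $v$. If $v$ and $v'$ are neighbors, then $y_v$ and $y_{v'}$ are joined within $B_{5h}(v)$, by a path of length at most $(11h)^d$. In the same way, a large vertex $x$ is joined to $y_x$.

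For (i), let $x\ne x'$ and follow a shortest lattice path from $x$ to $x'$. Its vertices have depth greater than $8h$, so the $|x-x'|+2$ connecting paths stay in $\Lambda$.

For (ii), let $x$ be large, and follow a shortest lattice path to a vertex $v$ at distance $2h$ from $\Lambda$. This joins $x$ to $y_v\notin\Lambda$, so $x\leftrightarrow\partial\Lambda$. Conversely, every vertex $x'\in\partial\Lambda$ satisfies $|x-x'|\ge8h$.
\end{proof}

\end{document}
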